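\documentclass[10pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\GG{{\mathbb G}}
\def\Aff{{\mathbb A}}
\def\ra{\rightarrow}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Linearity of the Automorphisms of Real Spheres\\ and Anisotropic Affine Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parindent0ex
\parskip1.2ex

\begin{abstract}\noindent
We prove that all automorphisms of an affine quadric of dimension at least 2 over a field are affine linear whenever its quadric at infinity is smooth and has no rational point. In particular, the group of real polynomial automorphisms of the sphere $S^n$ is $O(n+1)$ for every $n$. This answers a question of Totaro.
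\end{abstract}

\section{Introduction}

Let $V$ be a vector space of dimension $N$ over a field $k$, and let $f$ be a polynomial of degree 2 on $V$ with quadratic part $q$. We call $X:=\{f=0\}\subset V$ an affine quadric and $Q:=\{q=0\}\subset\PP(V)$ its quadric at infinity, and we write $\Aut(X)$ for the group of automorphisms of the $k$-scheme $X$. In this paper we determine $\Aut(X)$ when $Q$ is smooth and $q$ is anisotropic, that is, $Q(k)=\emptyset$. If $\operatorname{char}k\ne2$, smoothness is a consequence of anisotropy.

For isotropic $q$ and $N\ge3$ the group $\Aut(X)$ is infinite-dimensional (\cite{T}, Lemma 1.1). Indeed, $X$ then carries a non-trivial action $\theta_s$ of the additive group, and every invariant function $h$ gives an automorphism $x\mapsto\theta_{h(x)}(x)$. For anisotropic $q$ the orthogonal group supplies no such action, and Totaro \cite{T} raised the question of whether any non-linear automorphisms exist, with the real spheres as the principal case. The following theorem shows that they do not.

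\begin{theorem}\label{main}
Let $k$ be any field, and let $X\subset V$ and $X'\subset V'$ be affine quadrics of dimension at least 2 over $k$ with smooth quadrics at infinity. If the quadric at infinity of $X$ has no $k$-point, then every isomorphism $X'\ra X$ is the restriction of an affine linear isomorphism $V'\ra V$.
\end{theorem}

\begin{corollary}\label{sphere}
For every $n\ge2$ the automorphism group of the real affine variety $S^n=\{x_0^2+\dots+x_n^2=1\}$ is $O(n+1)$. In other words, a polynomial bijection of the unit sphere with polynomial inverse is an isometry.
\end{corollary}

\begin{corollary}\label{complement}
If $Q\subset\PP(V)$ is a smooth quadric of positive dimension without $k$-points, then every automorphism of $\PP(V)\setminus Q$ is projective linear.
\end{corollary}

Totaro proved these statements about automorphisms under the additional assumption that $q$ has first Witt index 1 (\cite{T}, Theorem 2.3). For spheres this covers exactly the dimensions $n=1,2,4,8,\dots$ (\cite{T}, Corollary 2.4). His argument is that a non-linear automorphism would contract the divisor $Q$, so that $Q$ would be ruled, and this is excluded by a theorem of Karpenko \cite{K}. The argument cannot reach any other sphere, because the real quadric $\{x_0^2+\dots+x_n^2=0\}$ is ruled whenever $n$ is not a power of 2 (\cite{T}, Section 3). Theorem \ref{main} has no condition on the Witt index, and it settles the question completely in characteristic different from 2. In characteristic 2 Totaro's theorem also allows $Q$ to be regular but not smooth; we do not treat that case.

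Our proof also answers a question on projective quadrics. A cylinder in a variety is a non-empty open subset isomorphic to a product $Z\times\Aff^1$. A variety containing a cylinder is ruled. Dubouloz, Kim, Kishimoto and Won \cite{DKKW} note that the real quadric threefold without real points contains no cylinder, and they record as an open problem whether such quadrics can contain cylinders in higher dimensions.

\begin{corollary}\label{cylinder}
A smooth projective quadric of dimension at least 3 over a field contains a cylinder if and only if it has a rational point.
\end{corollary}

We work with the cone $C=\{q=0\}\subset V$ and its loops, that is, the Laurent series $x(\tau)$ with $q(x(\tau))=0$. To every cycle of loops that is invariant under scaling and under rotation of $\tau$ we attach an index modulo 2. The cycle of loops without poles has index 1. On the other hand, by restricting repeatedly to loops in $\tau^2$ we show that a cycle has index 0 unless it contains all constant loops. A non-linear automorphism of $C$ would deform a cycle of the first kind into one of the second.

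Several ingredients come from elsewhere. Models of loop spaces by Laurent polynomials, and the products of weights in (\ref{Pj}), go back to Givental \cite{G}. The comparison of loops with their double covers is an algebraic counterpart of the use of Smith theory in Floer cohomology by Seidel \cite{Se} and Shelukhin \cite{Sh}. The deformation is obtained by replacing the parameter of a family of automorphisms by an invariant function, as in the construction of $\theta_{h(x)}(x)$ above (see also \cite{HI}, Proposition 2.1).

In Section \ref{methods} we construct the index and prove its vanishing property. In Section \ref{cones} we apply it to the automorphisms of $C$, and in Section \ref{general} we deduce Theorem \ref{main} by degenerating $X$ to $C$. The corollaries are proved in Section \ref{corollaries}.

\section{General Methods}\label{methods}

Until the end of Section \ref{general} we assume that $N\ge3$, that $Q$ is smooth and that $q$ is anisotropic. Put $b(x,y):=q(x+y)-q(x)-q(y)$. The smoothness of $Q$ means that $b(x,\cdot)\ne0$ for every non-zero $x\in C(\bar k)$. The cone $C$ is geometrically integral and normal, and its smooth locus is $C^*:=C\setminus\{0\}$. A subvariety is an integral closed subscheme over $k$; it need not be geometrically integral.

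Let $T:=\GG_m^2$, with basic characters $\lambda$ and $u$ written additively, and let $R:=\ZZ[\lambda,u]$. For a quasi-projective $T$-scheme $S$ with linearized action we denote by $A^T(S)$ its equivariant Chow group, which is a graded $R$-module. We use the following standard properties (see \cite{EG} and Chapters 1, 2 of \cite{F}).

(P1) The $R$-module $A^T(S)$ is generated by the classes of $T$-stable subvarieties.

(P2) If $S'\subset S$ is closed and $T$-stable, the sequence $A^T(S')\ra A^T(S)\ra A^T(S\setminus S')\ra0$ is exact. Pull-back is surjective along an equivariant morphism that is a Zariski locally trivial bundle of affine spaces.

(P3) A regular function $g$ of weight $\chi$ on $S$ defines an $R$-linear intersection map $A^T(S)\ra A^T(S\cap\{g=0\})$, compatible with restriction to open subsets. Its composition with push-forward to $S$ is multiplication by $\chi$. If $g$ does not vanish identically on a stable subvariety $W$, this map takes $[W]$ to the divisor of $g|_W$.

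(P4) Let $T$ act on $\PP^1$ so that the affine coordinate has weight $\chi$, and let $\Gamma\subset\PP^1\times S$ be a stable subvariety dominating $\PP^1$. Then its fibers satisfy $[\Gamma_0]-[\Gamma_\infty]=\chi\cdot\pr_{S*}[\Gamma]$ in $A^T(S)$.

Property (P1) is part of Theorem 2.1 of \cite{B}, and it holds over any field for the following reason. An equivariant class is represented by a $T$-stable cycle on $S\times E$ for some diagonal representation $E$. Degenerating this cycle by scaling the coordinates of $E$ one at a time, we obtain an equivalent $T$-stable cycle that is stable under all these scalings. Its components are products of a stable subvariety $W\subset S$ and a coordinate subspace, and such a product represents $[W]$ multiplied by a product of weights.

For a representation $E$ of $T$ we have $A^T(E)=R$. The class $\mu(W)\in R$ of a stable subvariety $W\subset E$ is its multidegree, a homogeneous polynomial of degree $\operatorname{codim}W$. If $T$ acts on $E$ by a single character $\chi$, the multidegree of a cone of degree $d$ and codimension $c$ is $d\chi^c$. For a closed stable subset $S\subset E$ let $I(S,E)\subset R$ be the image of $A^T(S)$. By (P1) it is the ideal generated by the multidegrees of the stable subvarieties of $S$.

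If $E'\subset E$ is a subrepresentation and the product $\Pi$ of the weights of $E/E'$ is non-zero, then
\begin{equation}\label{restrict}
I(S,E)\subset I(S\cap E',E').
\end{equation}
Indeed, applying (P3) to the coordinates that define $E'$ gives $\Pi\, I(S,E)\subset I(S\cap E',E)=\Pi\, I(S\cap E',E')$, and $\Pi$ can be cancelled.

We now introduce the spaces of loops. For $M\in\{1,2,4,8,\dots\}$ let
$$
E_M:=\Bigl\{x=\sum_{-M\le i<3M}x_i\tau^i:\ x_i\in V\Bigr\},
$$
with $(l,t)\in T$ acting by $x(\tau)\mapsto l\,x(t\tau)$. Write $q(x)=\sum_i q_i(x)\tau^i$. The coordinates of $x_i$ have weight $\lambda+iu$, and $q_i$ has weight $2\lambda+iu$. Define closed subschemes of $E_M$ by
$$
J_M:=\{q_i=0\ \hbox{for}\ i<2M\},\qquad L_j:=J_M\cap\{x_i=0\ \hbox{for}\ i<j\},
$$
where $-M\le j\le M$. Thus $L_{-M}=J_M$, and $L_M$ is a linear subspace. We identify $V$ with the subspace $V\tau^0$ of $E_M$, so that $C=J_M\cap V$ is the set of constant loops. Finally, put
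\begin{equation}\label{Pj}
P_j=P_j^M:=\prod_{-M\le i<j}(\lambda+iu)^N\prod_{2j\le i<2M}(2\lambda+iu).
\end{equation}
Note that $\deg P_j=\deg P_0+(N-2)j$ is strictly increasing in $j$.

\begin{lemma}\label{strata}
For $j<M$ the map $\pi_j:L_j\setminus L_{j+1}\ra C^*$, $x\mapsto x_j$, is a Zariski locally trivial bundle of affine spaces. Every $L_j$ is irreducible and generically reduced, of dimension $N(3M-j)-2(M-j)$ and of multidegree $P_j$.
\end{lemma}

\begin{proof}
In the linear space $\{x_i=0\ \hbox{for}\ i<j\}$ the scheme $L_j$ is defined by the $2(M-j)$ equations $q_{2j}=\dots=q_{2M-1}=0$. The first of them is $q(x_j)=0$. The others have the form
$$
b(x_j,x_{j+i})+(\hbox{a polynomial in }x_{j+1},\dots,x_{j+i-1})=0,\qquad 1\le i<2(M-j),
$$
where $j+i<3M$. Locally over $C^*$ they can be solved successively for one coordinate of each $x_{j+i}$. This proves the first assertion and shows that $L_j\setminus L_{j+1}$ is smooth and irreducible of the stated dimension.

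The linear space $L_M$ also has the stated dimension, and these dimensions strictly decrease with $j$. By the number of equations, no component of $L_j$ has dimension smaller than the stated one. Hence no component lies in $L_{j+1}$, and $L_j$ is an irreducible, generically reduced complete intersection. Its multidegree is the product of the weights of its equations.
\end{proof}

\begin{proposition}\label{ideal}
The ideal $I(J_M,E_M)$ is generated by $P_{-M},\dots,P_M$.
\end{proposition}

\begin{proof}
We show by descending induction that $I(L_j,E_M)=(P_j,\dots,P_M)$. This is clear for the linear space $L_M$. Let $j<M$. The stable subvarieties of $C^*$ are the punctured cones $\hat Z\setminus\{0\}$ over the subvarieties $Z\subset Q$. By (P1), (P2) and Lemma \ref{strata}, the module $A^T(L_j)$ is generated by the image of $A^T(L_{j+1})$ together with arbitrarily chosen extensions to $L_j$ of the classes $[\pi_j^{-1}(\hat Z\setminus\{0\})]$.

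To choose an extension, start with the subvariety
$$
\{x\in E_M:\ x_i=0\ \hbox{for}\ i<j,\ x_j\in\hat Z\}
$$
and apply (P3) successively to $q_{2j+1},\dots,q_{2M-1}$. The result is a class on $L_j$. Where $x_j\ne0$, each of these equations locally eliminates one coordinate, so the class restricts to $[\pi_j^{-1}(\hat Z\setminus\{0\})]$. If $c$ is the codimension of $Z$ in $Q$, the image of this class in $R$ is
$$
\prod_{-M\le i<j}(\lambda+iu)^N\cdot\deg Z\cdot(\lambda+ju)^{c+1}\prod_{2j<i<2M}(2\lambda+iu)
=\frac{\deg Z}{2}\,(\lambda+ju)^cP_j.
$$
By Springer's theorem an anisotropic quadratic form remains anisotropic over every extension of odd degree (\cite{EKM}, Corollary 18.5, in any characteristic). So all closed points of $Q$ have even degree. Since $\deg Z$ is the degree of a zero-cycle on $Q$, it is even, and the above polynomial lies in $(P_j)$.
\end{proof}

Let ${\mathfrak p}$ be the prime ideal $(2,\lambda)$ of $R$, so that $R/{\mathfrak p}=\FF_2[u]$.

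\begin{lemma}\label{independent}
If $\sum_{j=-M}^Ma_jP_j=0$ with $a_j\in R$, then $a_0\in{\mathfrak p}$.
\end{lemma}

\begin{proof}
Let $v_2$ be the 2-adic valuation, and consider the Gauss valuation $v$ on $\QQ(\lambda,u)$ given by
$$
v\Bigl(\sum c_{rs}\lambda^ru^s\Bigr):=\min_{r,s}\bigl((N-1)v_2(c_{rs})+2r\bigr).
$$
It is non-negative on $R$ and positive there exactly on ${\mathfrak p}$, so its residue field contains $\FF_2(u)$. We have $v(\lambda^{N-1}/4)=0$. By the definition of $v$, the residue $\xi$ of $\lambda^{N-1}/4$ is transcendental over $\FF_2(u)$.

For odd $i$ both $\lambda+iu$ and $2\lambda+iu$ have value 0 and residue $u$. For even $j$ the element $(\lambda+ju)^{N-1}/4$ has value 0. Its residue is $\xi$ if $N>3$, because then $v(ju)>v(\lambda)$, and it is $\xi+(j/2)^2u^2$ if $N=3$. Now (\ref{Pj}) gives
$$
\frac{P_{j+1}}{P_j}=\frac{(\lambda+ju)^{N-1}}{2\,(2\lambda+(2j+1)u)}.
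$$
This quotient has value $N-1$ for even $j$ and $-(N-1)$ for odd $j$. Moreover, for even $j$ the residue of $P_{j+2}/P_j$ is a polynomial of degree exactly 1 in $\xi$ over $\FF_2(u)$.

Consequently $v(P_j/P_0)>0$ for odd $j$, whereas $P_{2i}/P_0$ has value 0 and its residue is a rational function of $\xi$ of order $-i$ at $\xi=\infty$. These residues are linearly independent over $\FF_2(u)$, since their orders are distinct. Dividing the given relation by $P_0$ and passing to residues, we obtain $a_0\in{\mathfrak p}$.
\end{proof}

By Proposition \ref{ideal} and Lemma \ref{independent} there is a well-defined $R$-linear map
$$
\varepsilon_M:I(J_M,E_M)\ra\FF_2[u],\qquad\varepsilon_M\Bigl(\sum a_jP_j\Bigr):=a_0\bmod{\mathfrak p}.
$$
This is the index mentioned in the Introduction. The subscheme $L_0$ has index 1. The purpose of this section is the following vanishing statement.

\begin{proposition}\label{vanishing}
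If $W\subset J_M$ is a $T$-stable subvariety that does not contain $C$, then $\varepsilon_M(\mu(W))=0$.
\end{proposition}

\begin{proof}
Suppose first that $M=1$. Since $W\cap V$ is a proper closed subset of $C$, all its subvarieties have codimension at least 2 in $V$. By (\ref{restrict}) with $E'=V$, the polynomial $\mu(W)$ is therefore divisible by $\lambda^2$. Write $\mu(W)=a_{-1}P_{-1}+a_0P_0+a_1P_1$, where
\begin{align*}
P_{-1}&=(2\lambda-2u)(2\lambda-u)\cdot2\lambda(2\lambda+u),\\
P_0&=(\lambda-u)^N\cdot2\lambda(2\lambda+u),\\
P_1&=(\lambda-u)^N\lambda^N.
\end{align*}
The vanishing of the coefficient of $\lambda$ in $\mu(W)$ means that
$$
2u^2a_{-1}(0,u)+(-u)^Na_0(0,u)=0.
$$
Hence $a_0(0,u)$ is divisible by 2, that is, $a_0\in{\mathfrak p}$.

Assume now that the proposition holds for $M$, and let $W\subset J_{2M}$. The map $\iota:x(\tau)\mapsto x(\tau^2)$ identifies $E_M$ with the subspace of even elements of $E_{2M}$. It is the identity on $V$, and $\iota^{-1}(J_{2M})=J_M$. The action induced on $E_M$ is the original one composed with the isogeny $(l,t)\mapsto(l,t^2)$. The two actions have the same stable subvarieties, and multidegrees for the new action are obtained from the old ones by the ring homomorphism
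$$
\sigma:R\ra R,\qquad\sigma(\lambda)=\lambda,\quad\sigma(u)=2u.
$$
By (\ref{restrict}), $\mu(W)$ is thus an $R$-linear combination of polynomials $\sigma(\mu(W'))$, where the $W'$ are stable subvarieties of $\iota^{-1}(W)\subset J_M$. None of the $W'$ contains $C$. Since $\sigma({\mathfrak p})\subset{\mathfrak p}$, Proposition \ref{ideal} and the induction hypothesis yield
$$
\mu(W)=\sum_{j=-M}^Mc_j\,\sigma(P_j^M),\qquad c_j\in R,\quad c_0\in{\mathfrak p}.
$$
Separating the even and odd values of $i$ in (\ref{Pj}), we see that $P_{2j}^{2M}=d_j\,\sigma(P_j^M)$, where $d_j$ is a product of factors $\lambda+iu$ and $2\lambda+iu$ with $i$ odd. In particular, $d:=\prod_jd_j$ does not lie in ${\mathfrak p}$. We have
$$
d\,\mu(W)=\sum_jc_j\,\frac{d}{d_j}\,P_{2j}^{2M},
$$
and so $d\cdot\varepsilon_{2M}(\mu(W))=0$. As $\FF_2[u]$ is a domain, $\varepsilon_{2M}(\mu(W))=0$.
\end{proof}

\begin{remark}
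Anisotropy was used only in Proposition \ref{ideal}, and the factor 2 gained there cannot be spared. If $Q$ contains a line, the class constructed from it for $j=-1$ has multidegree
$$
\frac12(\lambda-u)^{N-3}P_{-1}=\frac{2\lambda-u}{(\lambda-u)^2}\,P_0.
$$
This class has larger dimension than $L_0$, and yet it differs from $P_0$ only by a unit of the local ring $R_{\mathfrak p}$. The argument of the next section rests on the absence of such classes.
\end{remark}

\section{Proof of Theorem \ref{main} for $X$ a cone}\label{cones}

In this section we take $X=X'=C$ and prove that every automorphism of $C$ is linear. Let $T$ act on $\PP^1$, with affine coordinate $a$, by $a\mapsto a/(lt)$. We need the following lemma.

\begin{lemma}\label{family}
Suppose that $C$ has a non-linear automorphism. Then for some $M$ there is a $T$-stable subvariety $\Gamma\subset\PP^1\times J_M$, dominating $\PP^1$, such that $[\Gamma_0]=[L_0]$ as cycles and $\Gamma_\infty$ does not contain $C$.
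\end{lemma}

Let us first see that no such $\Gamma$ can exist. By (P4),
\begin{equation}\label{relation}
P_0-\mu(\Gamma_\infty)=-(\lambda+u)\,\gamma,
\end{equation}
where $\gamma\in I(J_M,E_M)$ is the multidegree of the push-forward of $[\Gamma]$. The polynomial $\gamma$ is homogeneous of degree $\deg P_0-1$. By Proposition \ref{ideal} it is a combination of the $P_j$ with $j<0$, and so $\varepsilon_M(\gamma)=0$. The components of $\Gamma_\infty$ are $T$-stable and do not contain $C$, so Proposition \ref{vanishing} gives $\varepsilon_M(\mu(\Gamma_\infty))=0$. Applying $\varepsilon_M$ to (\ref{relation}), we obtain $1=0$. Thus the linearity of the automorphisms of $C$ follows from the lemma.

\begin{proof}[Proof of Lemma \ref{family}]
Let $\Phi$ be a non-linear automorphism of $C$. It fixes the origin, which is the only non-smooth point. Its differential there is a linear automorphism of the tangent cone, which is $C$ itself. After composing with the inverse of this differential, we can write
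$$
\Phi=\sum_{j=0}^mF_j,\qquad\Psi:=\Phi^{-1}=\sum_{j=0}^{m'}G_j.
$$
Here $F_j,G_j:V\ra V$ are homogeneous polynomial maps of degree $j+1$, $F_0=G_0=\mathrm{id}$, $m,m'\ge1$, and neither $F_m$ nor $G_{m'}$ vanishes identically on $C$. The maps
$$
\Phi_s(x):=s^{-1}\Phi(sx)=\sum_js^jF_j(x),\qquad\Psi_s(x):=\sum_js^jG_j(x)
$$
are mutually inverse automorphisms of $C$ over $k[s]$. We let them act on loops by substituting $s=a/\tau$.

{\bf Step 1. Construction of $\Gamma$.} Fix a power of two $M\ge m'(m+1)$, and set
$$
r:=2M+2m,\qquad E'':=\bigoplus_{2M+m\le i<3M}V\tau^i\subset E_M.
$$
Let $H$ be the scheme of jets $z\in V[\tau]/(\tau^r)$ with $q(z)\equiv0\bmod\tau^r$ and $z(0)\ne0$. As in Lemma \ref{strata}, it is a bundle of affine spaces over $C^*$, hence smooth and geometrically integral, and its dimension is $(N-1)r$. Every point of $H(\bar k)$ lifts to an arc in $C(\bar k[[\tau]])$. The class of $z$ modulo $\tau^r$ determines $\Phi_{a/\tau}(z)$ modulo $\tau^{2M+m}$, so we have a morphism
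$$
\Theta:\Aff^1\times H\ra\Aff^1\times(E_M/E''),\qquad(a,z)\mapsto\bigl(a,\Phi_{a/\tau}(z)\bigr).
$$
It is $T$-equivariant, because
$$
l\,\Phi_{a/(t\tau)}\bigl(z(t\tau)\bigr)=\Phi_{a/(lt\tau)}\bigl(l\,z(t\tau)\bigr).
$$
Take the closure of the image of $\Theta$, then its preimage in $\Aff^1\times E_M$, and let $\Gamma$ be the closure of this preimage in $\PP^1\times E_M$. This is a $T$-stable subvariety that dominates $\PP^1$, and $\Gamma_0\ne\emptyset$.

A dense set of $\bar k$-points of $\Gamma$ consists of pairs $(a,x)$ with
\begin{equation}\label{points}
x=\Phi_{a/\tau}(z)+e,\qquad z\in C(\bar k[[\tau]]),\quad e\in\tau^{2M+m}V_{\bar k}[[\tau]].
\end{equation}
The loop $\Phi_{a/\tau}(z)$ lies on $C$ and has a pole of order at most $m$. Hence $q(x)\equiv0\bmod\tau^{2M}$ for these points, and since $\Gamma$ is reduced, it is a subscheme of $\PP^1\times J_M$. Furthermore, $G_j(x)-G_j(\Phi_{a/\tau}(z))$ is divisible by $\tau^{2M+m-jm}$, and $2M+m-jm\ge j$ for $j\le m'$. Therefore $\Psi_{a/\tau}(x)-z$ has no pole. We conclude that on $\Gamma$, for $a\ne\infty$,
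\begin{equation}\label{equations}
\hbox{the coefficients of the negative powers of $\tau$ in}\quad\sum_{j=0}^{m'}a^j\tau^{-j}G_j(x)\quad\hbox{vanish.}
\end{equation}

{\bf Step 2. The dimension of $\Gamma$.} We claim that $\dim\Gamma\ge\dim L_0+1$. The computation is the one underlying the change of variables formula for arcs \cite{DL}.

Let $\omega$ be the nowhere vanishing form of top degree on $C^*$ obtained as the residue of a constant volume form on $V$ divided by $q$. It is homogeneous of degree $N-2$. Since $C$ is a normal cone of dimension at least 2, all invertible functions on $C^*$ are constant, so $\Phi^*\omega=c\,\omega$ with $c\in k^*$. Put ${\mathcal O}:=\bar k[[\tau]]$ and consider the endomorphism
$$
g(x):=\tau^m\Phi_{1/\tau}(x)=\tau^{m+1}\Phi(\tau^{-1}x)=\sum_j\tau^{m-j}F_j(x)
$$
of $C$ over ${\mathcal O}$. Over the fraction field of ${\mathcal O}$ we have $g^*\omega=c\,\tau^{m(N-2)}\omega$.

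Choose $z\in C(\bar k)$ with $F_m(z)\ne0$. Then $z$ and $g(z)$ are ${\mathcal O}$-points of $C^*$. The tangent modules $T_z$ and $T_{g(z)}$ are direct summands of $V\otimes{\mathcal O}$ of rank $N-1$, and $\omega$ trivializes their determinants. The cokernel of $dg:T_z\ra T_{g(z)}$ therefore has length $m(N-2)$. It follows that the induced map $T_z/\tau^rT_z\ra V\otimes{\mathcal O}/(\tau^r)$ has rank at least $(N-1)r-m(N-2)$ over $\bar k$. Up to the factor $\tau^m$, this map is the differential of $\Theta(1,\cdot)$ at the constant jet $z$.

The parameter $a$ contributes 1 more to the rank of $d\Theta$. The source of $\Theta$ is smooth and geometrically integral, so the rank of $d\Theta$ at any point is a lower bound for the dimension of the image. Adding $\dim E''=N(M-m)$, we obtain
$$
\dim\Gamma\ge1+(N-1)(2M+2m)-m(N-2)+N(M-m)=1+3NM-2M.
$$
By Lemma \ref{strata} the right-hand side equals $1+\dim L_0$.

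{\bf Step 3. The two fibers.} For $a=0$ the equations (\ref{equations}) become $x_i=0$ for $i<0$. Thus the scheme-theoretic fiber $\Gamma_0$ is a closed subscheme of $L_0$. It is also a non-empty Cartier divisor on $\Gamma$, so it has pure dimension $\dim\Gamma-1\ge\dim L_0$. Since $L_0$ is irreducible and generically reduced, $[\Gamma_0]=[L_0]$.

Dividing (\ref{equations}) by $a^{m'}$, we see that $\tau^{-m'}G_{m'}(x)$ has no pole for any point $x$ of $\Gamma_\infty$. If $x$ is a constant loop, this forces $G_{m'}(x)=0$, because $m'\ge1$. As $G_{m'}$ does not vanish identically on $C$, the fiber $\Gamma_\infty$ does not contain $C$.
\end{proof}

\section{Proof of Theorem \ref{main} for $X$ arbitrary}\label{general}

Write $f=q+\ell+c$, with $\ell$ linear and $c\in k$. Fix a graded vector space complement $U$ to the ideal $(q)$ in $k[V]$. Then $U$ is a complement to $(f)$ as well, and reduction modulo $f$ to an element of $U$ does not raise the degree. These statements persist under extension of scalars to any $k$-algebra.

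Thus a non-zero morphism $\varphi$ from $X$ to a vector space has a unique representative with components in $U$. We call its degree the degree of $\varphi$, and we denote by $\varphi^+$ the restriction to $C$ of its homogeneous part of top degree. The map $\varphi^+$ is not identically zero. Note also that if two polynomial maps of degree at most $d$ agree on $X$, then their parts of degree $d$ agree on $C$. We use the same notation, with primes, for $X'$.

The result of Section \ref{cones} enters through the following proposition.

\begin{proposition}\label{formal}
Let $g$ be an automorphism of $X\times_k\operatorname{Spec}k[[t]]$ over $k[[t]]$ that is the identity modulo $t$. Then $g$ has degree 1.
\end{proposition}

We first derive Theorem \ref{main} from it. The field $k$ is infinite, since over a finite field every quadratic form in at least three variables is isotropic. Let $\varphi:X'\ra X$ be an isomorphism, and let $d\ge1$ be its degree. For $v\in V'$ with $q'(v)\ne0$ consider the affine reflection and its linear part
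$$
\rho_v(x):=x-\frac{b'(x,v)+\ell'(v)}{q'(v)}\,v,\qquad s_v(x):=x-\frac{b'(x,v)}{q'(v)}\,v.
$$
In every characteristic, $\rho_v$ is an involution preserving $f'$.

Let $v,w\in V'$ be two non-isotropic vectors defined over $k$, and put $v_t:=v+t(w-v)$. Then $\varphi\circ\rho_{v_t}\rho_v\circ\varphi^{-1}$ is an automorphism of $X$ over the ring $k[t,1/q'(v_t)]\subset k[[t]]$, and it is the identity at $t=0$. By Proposition \ref{formal} it has degree 1. Setting $t=1$, we obtain an affine linear map $A:V\ra V$ with $\varphi\circ\rho_w\rho_v=A\circ\varphi$ on $X'$. If $A_1$ is the linear part of $A$, comparison of the terms of degree $d$ gives
$$
\varphi^+\circ s_ws_v=A_1\circ\varphi^+\quad\hbox{on }C'.
$$
Hence $s_ws_v$ maps the closed set $B:=\{z\in C'(\bar k):\varphi^+(z)=0\}$ into itself. Since $k$ is infinite, Zariski density shows that the same holds for all non-isotropic $v,w\in V'\otimes\bar k$.

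We claim that $B=\{0\}$. Otherwise take a non-zero $z\in B$ and any non-isotropic $v$, and put $y:=s_v(z)$. Let $y'\in C'(\bar k)$ satisfy $b'(y,y')\ne0$. Then $w:=y-y'$ has $q'(w)=b'(y,w)=-b'(y,y')\ne0$, and so $y'=s_w(y)=s_ws_v(z)$ lies in $B$. Because $Q'$ is smooth, the linear form $b'(y,\cdot)$ is non-zero, and such points $y'$ are dense in the irreducible cone $C'$. Thus $\varphi^+$ vanishes on $C'$, which is a contradiction.

Now let $\psi:=\varphi^{-1}$, and let $e\ge1$ be its degree. The terms of degree $2e$ in the identity $f'\circ\psi=0$ show that $\psi^+$ maps $C$ into $C'$. Since $\psi^+$ is not identically zero and $B=\{0\}$, the composition $\varphi^+\circ\psi^+$ is not identically zero on $C$. Therefore $\varphi\circ\psi=\mathrm{id}$ has degree $de$, and $d=e=1$. Finally, two affine linear maps that agree on an affine quadric are equal, so the affine linear extensions of $\varphi$ and $\psi$ are inverse to each other. This proves Theorem \ref{main}.

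It remains to prove the proposition. We do so by passing to leading terms, in the manner familiar for additive group actions (cf. \cite{DHM}).

\begin{proof}[Proof of Proposition \ref{formal}]
Write
$$
g(x)=x+\sum_{i\ge1,\,d\ge0}t^ig_{id}(x),\qquad g^{-1}(x)=x+\sum_{i\ge1,\,d\ge0}t^ih_{id}(x),
$$
where $g_{id}$ and $h_{id}$ are homogeneous of degree $d$ with components in $U$. Only finitely many values of $d$ occur. Suppose that $g_{id}\ne0$ for some $d\ge2$. Then the ratio $(d-1)/i$, taken over all pairs $(i,d)$ with $g_{id}\ne0$ or $h_{id}\ne0$, attains a positive maximum. Write it as $\alpha/\beta$ with positive integers $\alpha,\beta$.

Substitute $t=\delta^\alpha$ and conjugate by the homothety with ratio $\delta^\beta$. This turns $g$ into
$$
\tilde g(x):=\delta^\beta g(\delta^{-\beta}x)=x+\sum_{i,d}\delta^{\alpha i-\beta(d-1)}g_{id}(x),
$$
and $g^{-1}$ into a map $\tilde h$ of the same form. Both have coefficients in $k[[\delta]]$. Over $k((\delta))$ they are mutually inverse automorphisms of the quadric defined by $f_\delta:=q+\delta^\beta\ell+\delta^{2\beta}c$. The ring $k[[\delta]][V]/(f_\delta)$ has no $\delta$-torsion, so the identities expressing this fact already hold over $k[[\delta]]$. Setting $\delta=0$, we obtain mutually inverse automorphisms
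$$
x+\sum_{\alpha i=\beta(d-1)}g_{id}(x),\qquad x+\sum_{\alpha i=\beta(d-1)}h_{id}(x)
$$
of $C$. In each sum the terms have distinct degrees $d\ge2$ and components in $U$, and by the choice of $\alpha/\beta$ at least one of the two sums has a non-zero term. So $C$ has a non-linear automorphism, contrary to Section \ref{cones}.
\end{proof}

\section{Proofs of the Corollaries}\label{corollaries}

\begin{proof}[Proof of Corollary \ref{sphere}]
The real points are Zariski dense in $S^n$, so a polynomial bijection of the unit sphere with polynomial inverse is an automorphism of the real variety. By Theorem \ref{main} it extends to an affine linear automorphism of $\RR^{n+1}$. Such a map preserves the center of the sphere and is therefore orthogonal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complement}]
Let $\varphi$ be an automorphism of $Y:=\PP(V)\setminus Q$. The group $\Pic Y\simeq\ZZ/2$ is generated by ${\mathcal O}(-1)$, so $\varphi^*{\mathcal O}(-1)\simeq{\mathcal O}(-1)$. Hence $\varphi$ lifts to a $\GG_m$-equivariant automorphism $\tilde\varphi$ of $V\setminus C$. The function $(q\circ\tilde\varphi)/q$ is invertible on $Y$ and thus equals a constant $c\in k^*$. By Theorem \ref{main}, the isomorphism $\{q=1\}\ra\{q=c\}$ induced by $\tilde\varphi$ has the form $x\mapsto Ax+p$ with $A\in GL(V)$. By equivariance, its components are odd elements of the $\ZZ/2$-graded ring $k[V]/(q-1)$, so $p=0$. Since $\{q=1\}\ra Y$ is faithfully flat, $\varphi$ is induced by $A$.
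\end{proof}

\begin{proof}[Proof of Corollary \ref{cylinder}]
If $Q$ has a rational point, the complement of the tangent hyperplane section at that point is an affine space. Suppose conversely that $Q(k)=\emptyset$ and that $\Omega\simeq Z\times\Aff^1$ is a cylinder in $Q$. We pass from the cylinder to the cone as in \cite{KPZ}.

The variety $Z$ is smooth, so $\Pic\Omega=\Pic Z$. Shrinking $Z$, we may assume that it is affine and that ${\mathcal O}(1)$ is trivial on $\Omega$. The complement of $\Omega$ is then a divisor. Since $\dim Q\ge3$, the group $\Pic Q$ is generated by ${\mathcal O}(1)$, so this divisor is the zero set of a homogeneous element $h\in k[C]$ of positive degree. Thus
$$
C\setminus\{h=0\}\simeq(Z\times\GG_m)\times\Aff^1.
$$
Let $\theta_s$ be the translation by $s$ in the last factor. The function $h$ is invertible on this open set and is therefore invariant under $\theta_s$. Hence for every $e\ge1$ the maps $x\mapsto\theta_{\pm h(x)^e}(x)$ are mutually inverse automorphisms of the open set, different from the identity. For large $e$ both have the form $x\mapsto x+h(x)^2F(x)$ with $F$ regular on $C$. They therefore extend to non-linear automorphisms of $C$, which contradicts Theorem \ref{main}.
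\end{proof}

\end{document}
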